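\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\Proj}{\mathbf P}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemme}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remarque}[prop]{Remark}

\title{Transience of algebraic varieties of exponential degree in linear groups: the entropy threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
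\maketitle

\begin{abstract}
A Zariski dense random walk on a semi-simple group $G$ escapes exponentially fast from every fixed proper subvariety. We study how fast the degree of the variety may grow with time. When $G$ is simple of rank at most two, the walk escapes exponentially fast from all varieties of codimension $j$ and degree at most $e^{j\alpha n}$ if $\alpha<h/\dim G$, where $h$ is its asymptotic entropy. It is caught by such varieties if $\alpha>h/\dim G$. The same holds in every rank for generic pairs of generators. For arbitrary simple groups we determine the threshold up to an absolute constant factor.
\end{abstract}

\tableofcontents

\section{Introduction}

The Shannon theorem for random walks, due to Derriennic \cite{De} and to Kaimanovich and Vershik \cite{KV}, says that $e^{hn+o(n)}$ points are necessary and sufficient to catch a random walk of asymptotic entropy $h$ at time $n$. In a linear group one may try to catch the walk with an algebraic variety instead of a finite set. How large must its degree be?

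A fixed variety is not enough. Aoun \cite{Aoun} proved that a non elementary random walk on $SL_2(\R)$ with an exponential moment lies in a given proper subvariety with exponentially small probability. He obtained the same conclusion in split semi-simple real groups when the Lyapunov vector avoids finitely many hyperplanes. Related estimates appear in work of Bourgain and Gamburd \cite{BG}, Lubotzky and Meiri \cite{LM}, and He and de Saxc\'e \cite{HS}.

The strongest published result we know is that of Becker and Breuillard \cite[Theorem 1.3]{BB}. Let $X_1,\dots,X_n$ be independent random elements of a connected semi-simple group $G\subset GL_N(\CC)$. Let $1-\beta_i$ be the supremum of the masses that $X_i$ gives to cosets of proper algebraic subgroups. Then for every proper subvariety $\V$,
\begin{equation}\label{BB}
\p(X_1\cdots X_n\in \V)\le (1+\dim \V)^{1/2}\deg(\V)\,e^{-c_N\sum_i\beta_i}.
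\end{equation}
Here $c_N=\varepsilon_N4^{-N^2}$, where $\varepsilon_N>0$ comes from the height gap theorem. Thus the degree may grow exponentially, at some small rate. In this article we look for the exact rate.

Throughout, $G\subset SL_N(\CC)$ is a connected semi-simple algebraic group of dimension $d>0$; real groups are included by complexification. We fix a finitely generated Zariski dense subgroup $\Gamma$, with word length $|\cdot|$, and a probability measure $\mu$ whose support generates $\Gamma$. We assume that $\mu$ has finite entropy $H(\mu)$ and that $\sum_x\mu(x)\log(1+|x|)<\infty$. This holds for instance if $\mu$ is finitely supported. The variables $X_i$ are independent with law $\mu$, the walk $S_n=X_n\cdots X_1$ has law $\mu^n$, and
$$h=h(\mu)=\lim_{n\to\infty}\frac1nH(\mu^n).$$
This number is positive because $\Gamma$ is not amenable. The Shannon theorem states that $-\frac1n\log\mu^n(S_n)\to h$ a.s.

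Subvarieties are closed, nonempty and possibly reducible. The degree of a subvariety is the sum of the degrees of its irreducible components in the space of matrices, and $\codim\V=d-\dim\V$. We begin with $SL_2$.

\begin{theo}\label{sl2}
Let $G=SL_2(\CC)$.
\begin{enumerate}
\item If $0<\alpha<h/3$, then
$$\limsup_{n\to\infty}\Big[\sup_{\V\ne G,\ \deg\V\le e^{\alpha n}}\p(S_n\in\V)\Big]^{1/n}<1.$$
\item If $\alpha>h/3$, there are hypersurfaces $\V_n$ of degree at most $e^{\alpha n}$ such that a.s.\ $S_n\in\V_n$ for all large $n$.
\end{enumerate}
\end{theo}

In general the quotients of $G$ must be taken into account. Let $G_1,\dots,G_s$ be the simple factors of the adjoint group of $G$. For a nonempty $I\subset\{1,\dots,s\}$, put $G_I=\prod_{i\in I}G_i$ and $d_I=\dim G_I$, and let $h_I$ be the asymptotic entropy of the image of $\mu$ in $G_I$. Set
$$\delta=\min_I\frac{h_I}{d_I}>0.$$
We have $\delta\le h/d$, with equality if $G$ is simple (that is, if $s=1$).

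\begin{theo}\label{main}
\begin{enumerate}
\item If $0<\alpha<\delta/(180s)$, there are $C,c>0$ such that for every $n$ and every proper subvariety $\V$ of $G$,
\begin{equation}\label{est}
\p(S_n\in\V)\le C\Big(\deg(\V)^{1/\codim\V}\,e^{-\alpha n}\Big)^{c}.
\end{equation}
\item The same holds for all $0<\alpha<\delta$ in each of the following cases:
\begin{enumerate}
\item every simple factor of $G$ has rank one;
\item $G$ is simple of rank two;
\item $G$ is arbitrary, and every subgroup of $\Gamma$ is Zariski dense or virtually solvable.
\end{enumerate}
\item If $\alpha>\delta$, there are hypersurfaces $\V_n$ of degree at most $e^{\alpha n}$ such that a.s.\ $S_n\in\V_n$ for all large $n$. If $\alpha>h/d$ and $1\le j\le d$, there are such varieties of codimension $j$ and degree at most $e^{j\alpha n}$.
\end{enumerate}
\end{theo}

Theorem \ref{sl2} is a special case. For $SL_2$, $SL_3$, $Sp_4$ and the exceptional group of rank two, the range of degrees in (\ref{est}) is optimal in every codimension. Case (c) applies, in any $G$, to the free group generated by a pair outside a countable union of proper subvarieties of $G^2$, by a theorem of Breuillard, Green, Guralnick and Tao \cite{BGGT}.

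\begin{remarque}
We expect (\ref{est}) to hold for all $\alpha<\delta$ in every case, but we do not prove this. Example 2 shows where the method stops. Our constants $C,c$ depend on $\mu$ and $\alpha$, so the theorem does not contain the uniformity in the measure of (\ref{BB}).
\end{remarque}

As an application we obtain, in rank at most two, the exact asymptotic constant in the logarithmic escape theorem of \cite{BB}: the least degree of a polynomial vanishing on all products of $n$ elements of a finite generating set $S$, and not on $G$, is $|S^n|^{1/d+o(1)}$ (Corollary \ref{balls}).

\subsection{Outline of the paper}

Section \ref{sec-ex} contains two examples. Section \ref{sec-int} records two interpolation lemmas.

In Section \ref{sec-lin} we show that a connected subgroup of large codimension fixes a line in an irreducible representation whose highest weight is orthogonal to few roots. Chevalley's theorem is used in a similar spirit in \cite{Aoun} and \cite{BB}.

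In Section \ref{sec-exp} we prove that, if the highest weight is regular, the walk expands all finite subsets of the projective space at the full rate $h$. The proof adapts Kaimanovich's strip criterion \cite{Ka}. The strips are built from the map underlying the local structure theorem of Brion, Luna and Vust \cite{BLV}. Since $\Gamma$ need not be discrete, we use many absolute values, following Guentner, Higson and Weinberger \cite{GHW}. For groups with rapid decay, the relation between $h$ and convolution norms on $\ell^q$ is studied in \cite{ALSW}.

Section \ref{sec-proof} contains the proof of Theorem \ref{main}. Its key is a zero estimate, Theorem \ref{zero}, which turns expansion of families of subvarieties into a lower bound for degrees, with no loss in the exponent. It is modelled on the zero estimates of Masser and W\"ustholz \cite{MW} and Philippon \cite{Ph} for commutative groups.

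Section \ref{sec-app} gives two applications, and Section \ref{sec-open} lists open problems.

\section{Examples}\label{sec-ex}

This section is informal and is not used in the proofs.

\subsection{Example 1}

Consider the simple random walk on the free group generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Here $h=\frac12\log3$. Theorem \ref{main} says that the critical degrees for surfaces, curves and finite sets are $3^{n/6}$, $3^{n/3}$ and $3^{n/2}$.

To see the mechanism, suppose that a surface $\V$ of degree $D$ contains all possible values of $S_n$. Let $Z_l$ be the set of $g$ such that $S_lg\in\V$ a.s. It contains all possible values of $S_{n-l}$ and is cut out by equations of degree about $D$. So its components of codimension $j$ have total degree $O(D^j)$.

Translating a component of $Z_{l+m}$ by $S_m$ sends it into a component of $Z_l$. The dimension can increase only a bounded number of times. When it does not increase, components are sent to components, and families of subvarieties should grow by a factor $e^{hm}$ in $m$ steps. The components of $Z_{l+m}$ in question then have total degree about $e^{-hm}D^j$ at most. They lie on a surface of degree about $e^{-hm/j}D\le e^{-hm/3}D$. Repeating this down to time $0$ gives $D\ge e^{hn/3-o(n)}$.

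\subsection{Example 2}

Let $G=SL_4(\CC)$ and let $L$ be the stabilizer of two independent vectors. Its cosets have codimension $8$, and $d=15$. To reach the threshold $h/15$ we would need families of cosets of $L$ to grow at rate $8h/15$. But $L$ fixes no line in a representation with regular highest weight. We have to use pairs of cosets, and this gives only the rate $h/2$.

\section{Interpolation on algebraic groups}\label{sec-int}

From now on a \emph{nonzero polynomial} is a polynomial in the matrix entries which does not vanish identically on $G$. Left translations preserve the degrees of polynomials and of subvarieties.

\begin{lemme}\label{hyp}
A subvariety $\V$ of codimension $j\ge1$ lies in the zero set of a nonzero polynomial of degree at most $d\deg(\V)^{1/j}$.
\end{lemme}

\begin{proof}
By Chardin's bound for Hilbert functions \cite{Ch}, applied to each component, the restrictions to $\V$ of the polynomials of degree at most $D$ form a space of dimension at most $\deg(\V)\binom{D+d-j}{d-j}$. On $G$ the dimension is at least $\binom{D+d}{d}$, since $d$ of the coordinates are algebraically independent. The ratio of the two binomial coefficients is at least $(1+D/d)^j$. This exceeds $\deg\V$ for $D=\lfloor d\deg(\V)^{1/j}\rfloor$.
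\end{proof}

\begin{lemme}\label{points}
For $1\le j\le d$, any $M$ points of $G$ lie on a subvariety of codimension $j$ and degree $O_G(M^{j/d})$.
\end{lemme}

\begin{proof}
There is a finite surjective linear projection $G\to\CC^d$. By B\'ezout's inequality it is enough to treat $M=D^d$ points of $\CC^d$. Chow varieties are projective, so the $M$-tuples of points of projective $d$-space which lie on an effective cycle of codimension $j$ and degree at most $(dD)^j$ form a Zariski closed set. It suffices to show that this set contains a Euclidean neighborhood of the grid $\{1,\dots,D\}^d$.

Polynomials of degree at most $dD$ take arbitrary values on the grid. Hence, for every nearby tuple, the $j$ polynomials $\prod_{a=1}^D(x_i-a)$, $i\le j$, have small perturbations of degree at most $dD$ which vanish on the tuple. Their differentials remain independent at its points. These points therefore lie on components of codimension $j$ of the common zero set, whose total degree is at most $(dD)^j$.
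\end{proof}

\section{Linearization of stabilizers}\label{sec-lin}

\subsection{Rational representations}

Fix a maximal torus and a system of positive roots. Let $\g$ be the Lie algebra of $G$ and let $E_\gamma$ be root vectors. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation with highest weight $\lambda$. Let $f_\lambda$ be a nonzero linear form on $V_\lambda$ which vanishes on all weight spaces but the highest.

The \emph{support} $\theta(\lambda)$ is the set of simple roots not orthogonal to $\lambda$, and $r(\lambda)$ is the number of positive roots not orthogonal to $\lambda$. We have $|\theta(\lambda)|\le r(\lambda)=\sum_i r_i(\lambda)$, where $r_i$ counts the roots of $G_i$. The weight is \emph{$I$-regular} if its support contains all simple roots of $G_I$, and \emph{regular} if it contains all simple roots.

The projection $V_\lambda\otimes V_{\lambda'}\to V_{\lambda+\lambda'}$ defines the Cartan product $u\cdot u'$. After normalization, $f_{\lambda+\lambda'}(g(u\cdot u'))=f_\lambda(gu)f_{\lambda'}(gu')$. Since $G$ is irreducible, the product of nonzero vectors is nonzero. In particular there are equivariant maps of projective spaces $\Proj(V_\lambda)\to\Proj(V_{n\lambda})$ for all $n\ge1$.

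\begin{lemme}\label{wronski}
Let $G$ be simple of rank two, with simple roots $\gamma,\gamma'$, and suppose $\theta(\lambda)=\{\gamma\}$. There is an equivariant linear map $w:V_\lambda\otimes V_\lambda\to V_{2\lambda-\gamma}$ such that $w(u\otimes u')\ne0$ whenever $u,u'$ are linearly independent. Moreover $\gamma'\in\theta(2\lambda-\gamma)$.
\end{lemme}

\begin{proof}
Put $f=f_\lambda$ and $f'=f\circ E_\gamma\neq0$. The form $F=f\otimes f'-f'\otimes f$ is killed by $E_{-\gamma}$ and $E_{-\gamma'}$, so it generates a copy of $V_{2\lambda-\gamma}^*$. Let $w$ be the dual projection.

If $w(u\otimes u')=0$ and $u\ne0$, then $F(gu\otimes gu')=0$ for all $g$. This says that the rational function $f(gu')/f(gu)$ is killed by the right invariant vector field $E_\gamma$. It is also killed by $E_{-\gamma}$ and $E_{\pm\gamma'}$, because these kill $f$. The four elements generate $\g$, so the function is constant, and $u'\in\CC u$ by irreducibility. The last assertion holds because $\gamma$ and $\gamma'$ are not orthogonal.
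\end{proof}

\subsection{Lines fixed by a subgroup}

\begin{lemme}\label{line}
There is a finite set $\Lambda$ of nonzero dominant weights with the following property. Every Lie subalgebra $\mathfrak l\subset\g$ of codimension $\kappa\ge1$ stabilizes a line in some $V_\lambda$, where $\lambda\in\Lambda$ and
$$\kappa\le3r(\lambda).$$
If $G$ is simple of rank two and $\kappa\ge d/2$, then $\lambda$ can be taken regular.
\end{lemme}

\begin{proof}
The subalgebras of codimension $\kappa$ form a projective variety, and stabilizing a line in $V_\lambda$ is a closed condition. If a complex variety is covered by countably many closed subsets, it is covered by finitely many of them. So it is enough to find $\lambda$ for one $\mathfrak l$ at a time.

The algebra $[\mathfrak l,\mathfrak l]$ is the Lie algebra of the derived group $L'$ of the algebraic hull of $\mathfrak l$. The group $L'$ is connected and its radical is unipotent, so it has no nontrivial character. By Chevalley's theorem it is the stabilizer of a line, hence of a vector, in some representation. As $\dim G/L'\ge\kappa$, the algebra
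$$\CC[G]^{L'}=\bigoplus_{\nu\in\mathcal M}V_\nu^*\otimes V_\nu^{L'},\qquad \mathcal M=\{\nu:\ V_\nu^{L'}\ne0\},$$
contains $\kappa$ algebraically independent functions.

By the Cartan product, $\mathcal M$ is closed under addition. So some $\lambda\in\mathcal M$ has a support containing the supports of all elements of $\mathcal M$. The algebra $\mathfrak l$ acts on $V_\lambda^{L'}$ through an abelian quotient, and therefore stabilizes a line.

The monomials of degree at most $n$ in our $\kappa$ functions span a space of dimension $\binom{n+\kappa}{\kappa}$. They involve only weights $\nu\in\mathcal M$ of norm $O(n)$. There are $O(n^{|\theta(\lambda)|})$ such weights, and $\dim V_\nu=O(n^{r(\lambda)})$ for each, by Weyl's formula. Hence $\kappa\le2r(\lambda)+|\theta(\lambda)|\le3r(\lambda)$.

Finally let $G$ be simple of rank two and suppose that $\lambda$ is not regular. Lemma \ref{wronski} and the choice of $\lambda$ force $\dim V_\nu^{L'}=1$ for all $\nu\in\mathcal M$. The same count now gives $\kappa\le r(\lambda)+1$. Exactly one of the $(d-2)/2$ positive roots is orthogonal to $\lambda$, so $\kappa\le(d-2)/2$.
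\end{proof}

\subsection{Regular constituents of tensor powers}

Let $k_I(\lambda)$ be the least $k$ such that, for some $n\ge1$, the representation $V_{n\lambda}^{\otimes k}$ has an irreducible constituent with $I$-regular highest weight. If $\lambda$ is $I$-regular, then $k_I(\lambda)=1$.

\begin{lemme}\label{tensor}
If $r_i(\lambda)>0$, then $k_{\{i\}}(\lambda)\le60\dim G_i/r_i(\lambda)$. If $G$ is simple of rank two and $\lambda\neq0$, then $k_{\{1\}}(\lambda)\le2$.
\end{lemme}

\begin{proof}
In rank two, if $\theta(\lambda)=\{\gamma\}$, Lemma \ref{wronski} applied to $2\lambda$ gives the regular weight $4\lambda-\gamma$.

For the first assertion we may assume $G$ simple, since $V_\lambda$ is a tensor product of representations of the simple ideals of $\g$. We use two known results.
\begin{itemize}
\item (Liebeck and Simion \cite{LS}.) For every noncentral conjugacy class $\mathcal C$ of a simple algebraic group $G$, there is $k\le120\dim G/\dim\mathcal C$ such that every element of $G$ is a product of $k$ elements of $\mathcal C$.
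\item (Mumford \cite{Mu}.) Let $O_\lambda$ be the coadjoint orbit of $\lambda$ under a compact real form $K$ of $G$. If a rational dominant weight $\nu$ is a sum of $k$ elements of $O_\lambda$, then $V_{n\nu}$ occurs in $V_{n\lambda}^{\otimes k}$ for some $n\ge1$.
\end{itemize}
Identify $\g^*$ with $\g$ by the Killing form. Let $\mathcal C$ be the class of $\exp(t\lambda)$ for small $t\ne0$. It has dimension $2r(\lambda)$. Take $k$ as in the first result.

The product map $\mathcal C^k\to G$ is a submersion at some point $(c_1,\dots,c_k)$. After right translation, the image of its differential is $\sum_l\Ad(c_1\cdots c_{l-1})(1-\Ad c_l)\g$. Each summand is a conjugate of $[\g,\lambda]$. So $\sum_l\Ad(g_l)[\g,\lambda]=\g$ for some $(g_l)\in G^k$. This is a Zariski open condition, so it holds for some $(g_l)\in K^k$. At the corresponding point of $O_\lambda^k$ the sum map is a submersion. Its image is $K$-invariant and has an interior point, so it contains a regular rational dominant weight. The second result concludes.
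\end{proof}

\section{Random matrix products: expansion at the entropy rate}\label{sec-exp}

\subsection{Preliminaries}

We need only the following qualitative consequence of (\ref{BB}).

\begin{lemme}\label{weak}
For every $D$, we have $\p(P(S_n)=0)\to0$ uniformly over nonzero polynomials $P$ of degree at most $D$.
\end{lemme}

\begin{proof}
Let $S$ be a finite subset of the support of $\mu$ which generates $\Gamma$. Let $\Gamma_k$ be the group generated by $(S^k)^{-1}S^k$. We claim that $\Gamma_k$ is Zariski dense for large $k$.

Both $\Gamma_k$ and $x^{-1}\Gamma_kx$, for $x\in S$, lie in $\Gamma_{k+1}$. So the identity components of the closures of the $\Gamma_k$ stabilize to a normal subgroup $G'$ of $G$. The closure of $\bigcup_k\Gamma_k$ is also normal. The quotient by it is abelian, because $S$ maps to a single element, so this closure is $G$. The image of $\bigcup_k\Gamma_k$ in $G/G'$ is thus Zariski dense and locally finite. By the Jordan--Schur theorem it is virtually abelian. Hence $G'=G$, as claimed.

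For such $k$, every coset of a proper algebraic subgroup misses a point of $S^k$. Its $\mu^k$-mass is therefore bounded away from $1$. Apply (\ref{BB}) to blocks of $k$ steps.
\end{proof}

We will use absolute values $|\cdot|_v$ on the abstract field $\CC$. Every non archimedean absolute value of a subfield extends to $\CC$. So does the absolute value given by a complex embedding of a finitely generated subfield, since the embedding extends to an automorphism. On a vector space with a fixed basis, $\|\cdot\|_v$ denotes the maximum norm. The next lemma is a form of the discrete embeddability theorem of \cite{GHW}.

\begin{lemme}\label{places}
Let $A\subset\CC$ be a finitely generated ring. There is a finite set $\Sigma_0$ of absolute values with the following property. For every $R$ there is a finite set $\Sigma_1$ of absolute values such that, for every $R'$, the set
$$\{a\in A:\ |a|_v\le R\ \text{ for } v\in\Sigma_0,\quad |a|_v\le R'\ \text{ for }v\in\Sigma_1\}$$
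is finite.
\end{lemme}

\begin{proof}
The ring $A$ lies in a finite Galois extension of a purely transcendental field $\Q(t)$, $t=(t_1,\dots,t_l)$. Its elements are integral over $A_0=\Z[t][1/Q]$ for some nonzero $Q\in\Z[t]$. For $a\in A$, the polynomial $\prod_\sigma(Y-\sigma a)$, with $\sigma$ in the Galois group, has coefficients in $A_0$. These are bounded at $v$ in terms of the numbers $|\sigma a|_v$. It is therefore enough to treat $A_0$.

Let $\Sigma_0$ consist of $e^{\deg}$ and of the absolute values attached to the prime factors of $Q$ in $\Z[t]$. Given $R$, there are $n,n'$ such that every $a\in A_0$ bounded by $R$ on $\Sigma_0$ satisfies $Q^na\in\Z[t]$ and $\deg(Q^na)\le n'$. Points of $\CC^l$ with algebraically independent coordinates are Zariski dense. Choose finitely many of them so that evaluation at these points is injective on complex polynomials of degree at most $n'$. They define complex embeddings of $\Q(t)$, which give $\Sigma_1$. A bound on $\Sigma_1$ bounds the integer coefficients of $Q^na$.
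\end{proof}

\subsection{Strips of polynomial growth}

Fix $I$ and an $I$-regular weight $\nu$. Write $x\mapsto\bar x$ for the projection $G\to G_I$, and give $\bar\Gamma$ the induced word length. The next proposition says that the point $S_ny$ almost determines $\bar S_n$, even when $y$ is unknown.

\begin{prop}\label{strip}
For every $\varepsilon>0$ there are constants $n_0,B\ge1$ and sets $\mathcal S(z)\subset\bar\Gamma$, for $z\in\Proj(V_\nu)$, such that:
\begin{enumerate}
\item for all $z$ and all $t\ge1$, the set $\mathcal S(z)$ has at most $Bt^B$ elements of length at most $t$;
\item for all $g\in\Gamma$, $y\in\Proj(V_\nu)$ and $n\ge n_0$,
$$\p\big(\,\overline{gS_n}\in\mathcal S(gS_ny)\,\big)\ge1-\varepsilon.$$
\end{enumerate}
\end{prop}

\begin{proof}
View the Lie algebra $\g_I$ of $G_I$ as an ideal of $\g$. For $f\in V_\nu^*$ and $u\in V_\nu$ with $f(u)\ne0$, define $\psi(f,u)\in\g_I^*$ by
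$$\psi(f,u)(\xi)=\frac{f(\xi u)}{f(u)}.$$
For the coadjoint action we have
\begin{equation}\label{equiv}
\bar x^{-1}\cdot\psi(f,xu)=\psi(f\circ x,u).
\end{equation}
The form $\psi(f_\nu,u)$ vanishes on negative root vectors and equals $\nu$ on the Cartan subalgebra. Under the Killing form it is thus the sum of the regular semi-simple element $\nu_I=\nu|_{\g_I}$ and a combination of negative root vectors. Hence it lies in the closed orbit $O=G_I\cdot\nu_I\simeq G_I/T$, where $T$ is the maximal torus of $G_I$. We realize $G_I$ as a group of matrices of determinant one, with $T$ diagonal.

\medskip\noindent\emph{Step 1. For every $v$ and $\eta>0$ there are $n_1,R$ such that, for all nonzero $f,u$ and all $n\ge n_1$, with probability at least $1-\eta$ the form $\psi(f\circ S_n,u)$ is defined and has $v$-norm at most $R$.}

The image of $G$ spans $\End(V_\nu)$. By Lemma \ref{weak} we can choose $n_1$ so that every set of $\mu^{n_1}$-mass greater than $\eta/2$ spans $\End(V_\nu)$. Choose a finite set $F$ of mass at least $1-\eta/2$. For each of the finitely many $F'\subset F$ of mass greater than $\eta/2$, express the matrix units as linear combinations of elements of $F'$. We get $b>0$ such that
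$$\max_{x\in F'}|f(xu)|_v\ge b\|f\|_v\|u\|_v$$
for all these $F'$ and all $f,u$. So the set of $x\in F$ with $|f(xu)|_v<b\|f\|_v\|u\|_v$ has mass at most $\eta/2$. For the other $x\in F$, the norm of $\psi(f\circ x,u)$ is bounded independently of $f,u$. This proves the claim for $n=n_1$. For larger $n$, condition on the later steps and absorb them into $f$.

\medskip\noindent\emph{Step 2. For every $v$ and $R$, each $\zeta\in O$ with $\|\zeta\|_v\le R$ equals $b\cdot\nu_I$ for some $b\in G_I$, with $\|b^{\pm1}\|_v$ bounded in terms of $v$ and $R$.}

The $T$-bundle $G_I\to O$ is locally trivial for the Zariski topology. So there are finitely many polynomials $\phi_l,\chi_l$ with $\sum_l\chi_l\phi_l=1$ on $O$, and regular sections over the sets $\{\phi_l\ne0\}$. At the point $\zeta$, some $|\phi_l|_v$ is bounded below. The entries of the corresponding section are polynomials in $\zeta$ and $1/\phi_l(\zeta)$, so they are bounded. The inverse is bounded because the determinant is one.

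\medskip\noindent\emph{Step 3. Definition of the strips.}
Given a finite set $\Sigma$ of absolute values and numbers $R_v$, put
$$\mathcal S([u])=\{x\in\bar\Gamma:\ \|x^{-1}\cdot\psi(f_\nu,u)\|_v\le R_v\ \text{ for all }v\in\Sigma\},$$
and let this set be empty if $f_\nu(u)=0$. Write $\psi(f_\nu,u)=g_0\cdot\nu_I$. By Step 2, for $x\in\mathcal S([u])$ and $v\in\Sigma$ we can write $x^{-1}g_0=b_v(x)a_v(x)$, with $b_v(x)^{\pm1}$ bounded at $v$ and $a_v(x)\in T$. For $x,x'$ in the strip,
\begin{equation}\label{quot}
x^{-1}x'=b_v(x)\,a_v(x)a_v(x')^{-1}\,b_v(x')^{-1}.
\end{equation}
Call \emph{type} of $x$ the list of the integer parts of $\log|a|_v$, where $v\in\Sigma$ and $a$ runs over the diagonal entries of $a_v(x)$.

If $x,x'$ have length at most $t$, then $\|(x^{-1}x')^{\pm1}\|_v\le e^{O(t)}$. By (\ref{quot}), the coordinates of their types differ by $O(t)$. So the elements of the strip of length at most $t$ have only polynomially many types, uniformly in $u$. If $x,x'$ have the same type, then (\ref{quot}) gives $\|x^{-1}x'\|_v\le R_v'$, where $R'_v$ depends only on $v$ and $R_v$.

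\medskip\noindent\emph{Step 4. Choice of the parameters.}
Let $A$ be the ring generated by the entries of $\bar\Gamma$, and take $\Sigma_0$ from Lemma \ref{places}. For $v\in\Sigma_0$, choose $R_v$ by Step 1 with $\eta=\varepsilon/(2|\Sigma_0|)$. This fixes the numbers $R_v'$ for $v\in\Sigma_0$. Apply Lemma \ref{places} to their maximum to get $\Sigma_1$. For $v\in\Sigma_1\setminus\Sigma_0$, choose $R_v$ by Step 1 with $\eta=\varepsilon/(2|\Sigma_1|)$. Put $\Sigma=\Sigma_0\cup\Sigma_1$.

Now, for $x,x'$ of the same type, $x^{-1}x'$ belongs to a fixed finite set. This proves the first assertion. The second follows from (\ref{equiv}) and Step 1 applied to $f=f_\nu\circ g$.
\end{proof}

\subsection{Expansion}

If $\Gamma$ acts on a set $\Omega$, put $M\phi(y)=\E\,\phi(X_1y)$. For $1\le q<\infty$ this operator is a contraction of $\ell^q(\Omega)$, defined with the counting measure. We write $\|M^m\|_{q,\Omega}$ for the norm of its $m$-th power.

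\begin{defi}
The set $\Omega$ \emph{expands at rate $a$} if there are $q$ and $C$ such that $\|M^m\|_{q,\Omega}^q\le Ce^{-am}$ for all $m\ge0$.
\end{defi}

\begin{lemme}\label{funct}
\begin{enumerate}
\item The quantity $\|M^m\|_{q,\Omega}^q$ is nonincreasing in $q$.
\item The norm on a disjoint union of $\Gamma$-sets is the supremum of the norms.
\item If $\Omega\to\Omega'$ is equivariant, then $\|M^m\|_{q,\Omega}\le\|M^m\|_{q,\Omega'}$. Equality holds if all fibers have the same finite nonzero cardinality.
\end{enumerate}
\end{lemme}

\begin{proof}
For $q'\ge q$, Jensen's inequality gives $|M^m\phi|^{q'}\le(M^m|\phi|^{q'/q})^q$. This proves the first assertion, and the second is clear. For the third, let $\tilde\phi(y')$ be the $\ell^q$ norm of $\phi$ on the fiber over $y'$. Minkowski's inequality gives $\widetilde{M^m\phi}\le M^m\tilde\phi$. In the case of equal finite fibers, pulling back functions from $\Omega'$ gives the reverse inequality.
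\end{proof}

\begin{theo}\label{expand}
If $k=k_I(\lambda)$ is finite, then $\Proj(V_\lambda)$ expands at every rate $a<h_I/k$.
\end{theo}

\begin{proof}
By Lemma \ref{funct} we may replace $\lambda$ by a multiple. So assume that there is an equivariant surjection $\pi:V_\lambda^{\otimes k}\to V_\nu$, with $\nu$ an $I$-regular weight. Put $\Omega=\Proj(V_\lambda)$. We also write $\pi$ for the induced partially defined map $\Omega^k\to\Proj(V_\nu)$.

Fix a small $\varepsilon>0$, put $\eta=(k+2)\varepsilon$, and take the strips of Proposition \ref{strip}. Let $U_1,\dots,U_k$ be independent with law $\mu^l$, and write $Uy=(U_1y_1,\dots,U_ky_k)$ for $y\in\Omega^k$. Substitute one variable at a time in the nonzero multilinear form $f_\nu\circ\pi$. By irreducibility and Lemma \ref{weak}, we can fix $l$ so that $\pi(Uy)$ is defined with probability at least $1-k\varepsilon$, for every $y$.

Let $X$ have law $\mu^m$ and be independent of the $U_i$. Let $\mathcal G_y$ be the event that $\pi(Uy)$ is defined and
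$$\bar X\in\mathcal S(\pi(XUy)),\qquad |X|\le e^{\varepsilon m/B},\qquad\bar\mu^m(\bar X)\le e^{-(h_I-\varepsilon)m}.$$
The last two conditions hold with probability tending to one, by the logarithmic moment and the Shannon theorem. So for $m$ large, $\p(\mathcal G_y)\ge1-\eta$ for all $y$.

Split the kernel $N(y,z)=\p(XUy=z)$ on $\Omega^k$ as $N_1+N_2$, where
$$N_1(y,z)=\frac{1-\eta}{\p(\mathcal G_y)}\,\p(\mathcal G_y\text{ and }XUy=z).$$
Both kernels are nonnegative, with row sums $1-\eta$ and $\eta$. For fixed $z$, the events $\{XUy=z\}$ are disjoint as $y$ varies. So the column sums of $N_2$ are at most $1$. On the events counted in the column $z$ of $N_1$, the element $\bar X$ lies in $\mathcal S(\pi(z))$, is short, and has small mass. Hence the column sums of $N_1$ are at most
$$b=Be^{\varepsilon m}e^{-(h_I-\varepsilon)m}.$$
The Schur test gives
$$\|N\|_q\le(1-\eta)^{1-1/q}\,b^{1/q}+\eta^{1-1/q}.$$
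As $q\to\infty$, the $q$-th power of the right side tends to $b^{1-\eta}(1-\eta)^{-(1-\eta)}\eta^{-\eta}\le2b^{1-\eta}$. So $\|N\|_q^q\le3b^{1-\eta}$ for some $q>1$ depending on $m$.

Let $\phi,\chi\ge0$ be finitely supported functions on $\Omega$. Jensen's inequality in the variable $X$ gives
$$\langle M^{m+l}\phi,\chi\rangle^k\le\langle N\phi^{\otimes k},\chi^{\otimes k}\rangle.$$
By duality, $\|M^{m+l}\|_{q,\Omega}^q\le(3b^{1-\eta})^{1/k}$. Choose $\varepsilon$ so that $a<(1-\eta)(h_I-2\varepsilon)/k$, and then $m$ large. The last bound is then at most $e^{-a(m+l)}$. Taking powers completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

For $1\le j\le d$, let $\Omega_j$ be the set of irreducible subvarieties of $G$ of codimension $j$. The group $\Gamma$ acts on it by left translations. Theorem \ref{main} rests on the following zero estimate.

\begin{theo}\label{zero}
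Suppose that $\Omega_j$ expands at rate $ja$ for each $j=1,\dots,d$. Then for every $0<\alpha<a$ there are $C,c>0$ such that, for every $n$ and every nonzero polynomial $P$ of degree at most $D$,
$$\p(P(S_n)=0)\le C\,(De^{-\alpha n})^c.$$
\end{theo}

It is proved by repeating one step, in which both the time and the degree decrease.

\begin{prop}\label{descent}
Under the same assumption, there is $A\geq1$ with the following property. Let $n\ge l_0\ge\dots\ge l_d\ge0$ be integers. Let $P$ be a nonzero polynomial of degree at most $D$, with $p=\p(P(S_n)=0)>0$. Then there are $i\in\{0,\dots,d-1\}$ and a nonzero polynomial $P'$ such that
$$\deg P'\le(2/p)^Ae^{-a(l_i-l_{i+1})}D,\qquad\p\big(P'(S_{n-l_i})=0\big)\ge(p/2)^A.$$
\end{prop}

\begin{proof}
Let $\V$ be the zero set of $P$ in $G$, and put $m_i=l_i-l_{i+1}$. For an irreducible subvariety $W$, set $\phi_i(W)=\p(S_{l_i}W\subset\V)$. Then $\phi_i(G)=0$ and
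\begin{equation}\label{mart}
\phi_i(W)=\E\,\phi_{i+1}(S_{m_i}W).
\end{equation}
Call $W$ \emph{$i$-heavy} if
$$\phi_i(W)\ge2^{-1-i-\dim W}p,$$
and \emph{$i$-maximal} if it is maximal for inclusion among $i$-heavy varieties. Put $\tau=4^{-d}p/2$. For $i\le d$ and $W\ne G$, the thresholds above are all at least $2\tau$.

\medskip\noindent\emph{Step 1. The $i$-maximal varieties of codimension $j$ have total degree at most $\tau^{-j}\deg(G)D^j$.}

Let $g_1,\dots,g_j$ be independent with law $\mu^{l_i}$. Put $\mathcal C_0=\{G\}$. Let $\mathcal C_t$ be the set of irreducible components of the intersections $W'\cap g_t^{-1}\V$, where $W'\in\mathcal C_{t-1}$ and $g_tW'\not\subset\V$. The members of $\mathcal C_t$ have codimension $t$. By B\'ezout's inequality their total degree is at most $\deg(G)D^t$.

Let $W$ be $i$-maximal of codimension $j$. An irreducible $W'\supsetneq W$ is not $i$-heavy, and its threshold is at most half that of $W$. So
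$$\p(g_tW\subset\V,\ g_tW'\not\subset\V)=\phi_i(W)-\phi_i(W')\ge\tau.$$
Thus, given $g_1,\dots,g_{t-1}$ such that $W$ lies in a member of $\mathcal C_{t-1}$, it lies in a member of $\mathcal C_t$ with probability at least $\tau$. Hence $\p(W\in\mathcal C_j)\ge\tau^j$. Multiply by $\deg W$ and sum over $W$.

\medskip\noindent\emph{Step 2. Stable varieties have small total degree.}

For $i<d$, call $W$ \emph{$i$-stable} if $S_{m_i}W$ is $(i+1)$-maximal with probability at least $\tau$. By Lemma \ref{funct} we may use the same $q$ and $C$ for all the $\Omega_j$. Apply the expansion inequality to the function equal to $(\deg W)^{1/q}$ on the $(i+1)$-maximal members of $\Omega_j$, and to zero elsewhere. Translations preserve degrees, so Step 1 gives
\begin{equation}\label{stable}
\sum_{W\in\Omega_j,\ W\ i\text{-stable}}\deg W\le C\tau^{-q-j}\deg(G)\,\big(e^{-am_i}D\big)^j.
\end{equation}
In particular there are finitely many $i$-stable varieties.

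\medskip\noindent\emph{Step 3. The walk meets a stable variety.}

Let $\sigma_i$ be the probability that $S_{n-l_i}$ lies on an $i$-heavy variety of dimension at least $i$. Let $\sigma_i'$ be the probability that it lies on an $i$-stable variety. Since $\E\,\phi_0(\{S_{n-l_0}\})=p$, we have $\sigma_0\ge p/2$. Since $G$ is not heavy, $\sigma_d=0$.

If $W$ is $i$-heavy, then (\ref{mart}) shows that $S_{m_i}W$ is $(i+1)$-heavy with probability at least $2^{-2-i-\dim W}p\ge2\tau$. If moreover $W$ is not $i$-stable, then with probability at least $\tau$ this translate lies in an $(i+1)$-heavy variety of strictly larger dimension. The Markov property gives
$$\sigma_{i+1}\ge\tau(\sigma_i-\sigma_i').$$
Therefore $\sum_{i<d}\sigma'_i\ge\tau^dp/2$. So for some $i$ and $j$, the union of the $i$-stable varieties of codimension $j$ contains $S_{n-l_i}$ with probability at least $\tau^dp/(2d^2)$. Lemma \ref{hyp} applied to this union, together with (\ref{stable}), gives $P'$.
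\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Choose $0<\eta<1$ with $(1-\eta)^2a\ge\alpha$. We may assume $p=\p(P(S_n)=0)>0$, so that $D\ge1$. By adjusting $C$ we may also assume $\eta^{d+1}n\ge2$. Put $l_i=\lfloor\eta^{i+1}n\rfloor$, so that
$$l_i-l_{i+1}\ge(1-\eta)l_i-1.$$
Apply Proposition \ref{descent} repeatedly, always with these same $l_i$, until the remaining time is less than $l_0$. There are at most $2\eta^{-d-1}$ steps, and the time decreases in total by at least $(1-\eta)n$.

At each step the quantity $2/p$ is replaced by at most its $(A+1)$-th power. The final polynomial is nonzero and has a zero, so its degree is at least one. Hence
$$1\le(2/p)^{A'}e^{-(1-\eta)^2an}D,$$
with $A'$ independent of $n$ and $P$. This is the theorem with $c=1/A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{hyp} and Theorem \ref{zero}, it is enough for parts 1 and 2 to show that each $\Omega_j$ expands at rate $ja$. We need this for all $a<\delta/(180s)$ in part 1, and for all $a<\delta$ in part 2.

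Let $W\in\Omega_j$ and let $L$ be its stabilizer in $G$. Since $W$ contains a coset of $L$, we have $\kappa=\codim L\ge j$. By Lemma \ref{line}, the identity component $L^0$ fixes a line in some $V_\lambda$, with $\lambda\in\Lambda$ and $\kappa\le3r(\lambda)$. We get equivariant maps
$$G\cdot W\simeq G/L\longleftarrow G/L^0\longrightarrow\Proj(V_\lambda),$$
and the left one has finite fibers of constant cardinality. By Lemma \ref{funct}, the norms of $M^m$ on the orbit $G\cdot W$ are at most those on $\Proj(V_\lambda)$. As $\Lambda$ is finite, it remains to check that each $\Proj(V_\lambda)$ arising in this way expands at rate $\kappa a$. By Theorem \ref{expand}, we must bound $h_I/k_I(\lambda)$ from below for a suitable $I$.

\emph{Part 1.} Choose $i$ with $r_i(\lambda)\ge\kappa/(3s)$. By Lemma \ref{tensor},
$$\frac{h_{\{i\}}}{k_{\{i\}}(\lambda)}\ge\frac{h_{\{i\}}\,r_i(\lambda)}{60\dim G_i}\ge\frac{\kappa\delta}{180s}.$$

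\emph{Part 2(a).} Let $I=\{i:r_i(\lambda)>0\}$. Then $\lambda$ is $I$-regular and $\kappa\le3|I|=d_I$. So $h_I/k_I(\lambda)=h_I\ge\kappa\delta$.

\emph{Part 2(b).} If $\kappa\ge d/2$, we take $\lambda$ regular, and $h\ge\kappa h/d$. If $\kappa<d/2$, Lemma \ref{tensor} gives $h/k_{\{1\}}(\lambda)\ge h/2\ge\kappa h/d$.

\emph{Part 2(c).} Here we argue with $\Gamma$-orbits instead. Fix a regular weight $\nu$. The group $\Gamma\cap L$ is virtually solvable. So a subgroup $\Gamma_0$ of finite index in it lies in a Borel subgroup, and fixes a line in $V_\nu$. Use the maps $\Gamma\cdot W\leftarrow\Gamma/\Gamma_0\to\Proj(V_\nu)$. They show that $\Omega_j$ expands at every rate below $h$, and $h\ge d\delta\ge j\delta$.

\emph{Part 3.} The set $A_n=\{x:\mu^n(x)\ge e^{-(h+\varepsilon)n}\}$ has at most $e^{(h+\varepsilon)n}$ elements, and a.s.\ it contains $S_n$ for large $n$. Lemma \ref{points}, with $\varepsilon$ small, gives the assertion in codimension $j$. For hypersurfaces, choose $I$ with $h_I/d_I=\delta$ and form the analogous finite set in $G_I$. By Lemma \ref{hyp}, a nonzero polynomial on $G_I$ of degree $O(e^{(h_I+\varepsilon)n/d_I})$ vanishes on it. Its pullback to $G$ defines $\V_n$ for large $n$.
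\end{proof}

\section{Applications to word growth and to the Shannon theorem}\label{sec-app}

\subsection{Statement of the results}

Let $S$ be a finite set generating a Zariski dense subgroup of $G$, and let $\omega=\lim\frac1n\log|S^n|$. Let $D_n$ be the least degree of a nonzero polynomial vanishing on $S^n$. Becker and Breuillard \cite{BB} proved that $D_n$ grows exponentially, at a rate bounded below in terms of $d$ only. We compare this rate with $\omega$.

\begin{coro}\label{balls}
If $G$ is simple of rank at most two, then $\frac1n\log D_n\to\omega/d$. If $G$ is simple of any rank, all limit points of $\frac1n\log D_n$ lie between $\omega/(180d)$ and $\omega/d$.
\end{coro}

For finite sets our method is sharp in every rank. It gives a large deviation bound in the Shannon theorem. Such a bound fails for a symmetric walk of positive entropy on an amenable group; see \cite{GPT} for the related asymptotic R\'enyi entropies.

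\begin{coro}\label{shannon}
For any semi-simple $G$ and every $\varepsilon>0$,
$$\limsup_{n\to\infty}\Big[\p\big(\mu^n(S_n)\ge e^{-(h-\varepsilon)n}\big)\Big]^{1/n}<1.$$
\end{coro}

\subsection{Proofs}

\begin{proof}[Proof of Corollary \ref{balls}]
Lemma \ref{hyp} gives $D_n\le d|S^n|^{1/d}$.

For the lower bound, let $\mu$ be uniform on $S$. Fix a regular weight $\nu$, a point $y\in\Proj(V_\nu)$ and $\varepsilon>0$, and take $n_0$ from Proposition \ref{strip}. Let $\mu'$ be the law of $X=gS_{n_0}$, where $g$ is uniform on $S^m$ and independent of $S_{n_0}$. The support of $\mu'$ is $S^{m+n_0}$. For large $m$ it generates a Zariski dense subgroup, by the proof of Lemma \ref{weak}.

Let $Y$ be a finitely supported random element of $\langle S\rangle$, independent of $X$. With probability at least $1-\varepsilon$ we have $\bar X\in\mathcal S(XYy)$. On this event, $XY$ determines $X$ up to a number of choices polynomial in $m$. Therefore
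$$H(XY)-H(Y)=H(X)-H(X\mid XY)\ge\log|S^m|-\varepsilon\log|S^{m+n_0}|-O_\varepsilon(\log m).$$
Taking for $Y$ the successive positions of the $\mu'$-walk, we get the same lower bound for $h(\mu')$. Thus $h(\mu')/(m+n_0)$ can be made as close to $\omega$ as we wish.

A polynomial vanishing on $S^n$ has a translate vanishing on the support of $\mu'^{\,n'}$, where $n'=\lfloor n/(m+n_0)\rfloor$. Apply (\ref{est}) to $\mu'$ and to the zero set of this translate, which has probability one and degree at most $\deg(G)D_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shannon}]
An orbit map sends $\Gamma$ equivariantly to $\Proj(V_\nu)$, with $\nu$ regular. By Lemma \ref{funct} and Theorem \ref{expand}, $\Gamma$ expands at rate $h-\varepsilon/2$. The set $F=\{x:\mu^n(x)\ge e^{-(h-\varepsilon)n}\}$ has at most $e^{(h-\varepsilon)n}$ elements. Hence
$$\p(S_n\in F)^q\le\|M^n\mathbf 1_F\|_q^q\le Ce^{-\varepsilon n/2}.\qedhere$$
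\end{proof}

\section{Open problems and questions}\label{sec-open}

\begin{itemize}
\item Does (\ref{est}) hold for all $\alpha<\delta$ in every semi-simple group? By Theorem \ref{zero}, it would be enough to show that $G/L$ expands at every rate below $\delta\codim L$, uniformly in the algebraic subgroup $L$. Example 2 is a first test case.
\item Does Theorem \ref{main} hold in positive characteristic, or for measures of finite entropy on groups which are not finitely generated?
\end{itemize}

\end{document}
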